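\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\renewcommand{\setminus}{\smallsetminus}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\cll}{{\scriptstyle\mathbf L}}
\newcommand{\clh}{{\scriptstyle\mathbf H}}
\newcommand{\XX}{\mathfrak X}
\newcommand{\FF}{\mathfrak F}
\newcommand{\hf}{\clh\FF}
\newcommand{\lhf}{\cll\clh\FF}
\newcommand{\cA}{\mathcal A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cf}{\operatorname{cf}}

\title{Groups at every level of Kropholler's hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Kropholler \cite{k} associated to each isomorphism closed class of groups $\XX$ an increasing family of classes $\clh_\alpha\XX$, indexed by the ordinals.
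\begin{itemize}
\item The first class is $\clh_0\XX=\XX$.
\item A group $G$ lies in $\clh_{\alpha+1}\XX$ when some finite dimensional contractible $G$-complex has all of its stabilizers in $\clh_\alpha\XX$. Here a $G$-complex is a CW-complex on which $G$ acts by permuting the cells, the stabilizer of each cell fixing it pointwise.
\item At a limit ordinal $\alpha$ one takes the union of the preceding classes.
\end{itemize}
We write $\clh\XX$ for the union of the whole family, and $\cll\clh\XX$ for the class of groups in which every finite subset lies in an $\clh\XX$-subgroup. The case of most interest is the class $\FF$ of finite groups. The following is known about the length of the hierarchy in that case, with $<$ denoting strict inclusion.
\begin{itemize}
\item Dicks, Kropholler, Leary and Thomas bounded the cardinalities of the abelian groups in each class $\clh_\alpha\FF$ \cite[Theorem 7.9]{dklt}. They conjectured that the hierarchy stops, that is, that $\clh_\alpha\FF=\hf$ for some $\alpha$ \cite[Conjecture 7.14]{dklt}.
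\item Januszkiewicz, Kropholler and Leary \cite[Theorem 1.1]{jkl} proved that $\clh_\alpha\FF<\clh_{\alpha+1}\FF$ for all $\alpha\le\omega_1$. They used the groups with fixed point properties from \cite{abjlms}, and their examples have torsion.
\item Fournier-Facio and Sun \cite[Section 5.5]{ffs} found a finitely generated torsion-free simple group in $\clh_{\alpha+1}\FF\setminus\clh_\alpha\FF$ for each countable $\alpha\ge1$.
\end{itemize}
We show that the hierarchy never stops, so that the conjecture is false. We also show that, in spite of this, it does not exhaust $\lhf$.

\begin{theorem}\label{main}\
\begin{enumerate}
\item For every ordinal $\alpha$ we have $\clh_\alpha\FF<\clh_{\alpha+1}\FF$. The difference contains a torsion-free group which has exactly two conjugacy classes, and so is simple.
\item An abelian group belongs to $\hf$ if and only if its cardinality is at most $\aleph_\omega$.
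\item $\hf<\lhf$. The least cardinality of a group in $\lhf\setminus\hf$ is $\aleph_{\omega+1}$.
\end{enumerate}
\end{theorem}

The new content of (ii) is the `only if' part; compare \cite[Section 7]{dklt}. One consequence is that the additive group of real numbers lies in $\hf$ exactly when $2^{\aleph_0}<\aleph_\omega$, a statement which is independent of ZFC.

Part (i) is an instance of a dichotomy, Theorem \ref{general}: for any subgroup closed class $\XX$, either $\clh\XX=\XX$ or every step of the hierarchy over $\XX$ is strict. The corresponding results in \cite{jkl,ffs} treat countable ordinals, and they assume that $\clh_1\XX\setminus\XX$ contains a countable group and that either $\FF\subseteq\XX$ or this group is torsion-free. The dichotomy comes from the following embedding theorem, in which there is no restriction on the size of $H$.

\begin{theorem}\label{embed}
Every group $H$ is a subgroup of a group $H^\sharp$ with the following properties.
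\begin{enumerate}
\item $H$ fixes a point in every finite dimensional acyclic $H^\sharp$-complex.
\item If $\XX$ is subgroup closed and $H\in\clh\XX$, then $H^\sharp\in\clh\XX$.
\item If $H$ is torsion-free then so is $H^\sharp$.
\item $|H^\sharp|\le\sup_{d<\omega}(|H|+2)^{\aleph_d}$.
\end{enumerate}
\end{theorem}

The plan of climbing the hierarchy by means of a fixed point theorem is taken from \cite{jkl}. There the fixed points are obtained by embedding a countable group in a finitely generated one. A different mechanism is needed beyond $\omega_1$, because every $\hf$-group of cardinality less than $\aleph_\omega$ already lies in $\clh_{\omega_1+1}\FF$. Ours uses long sequences of commuting elements, and needs neither Smith theory nor small cancellation. It produces uncountable groups, so at countable levels it does not recover the finitely generated examples of \cite{ffs}.

Section 2 reviews closure properties of $\clh\XX$. Section 3 contains the main argument, Section 4 proves Theorem \ref{embed}, and Section 5 proves Theorem \ref{main}. All of this takes place in ZFC. In Section 6 we assume the generalized continuum hypothesis and find the least cardinality of a group in $\clh_{\alpha+1}\FF\setminus\clh_\alpha\FF$ for every $\alpha>\omega_1$.

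\section{Review of the closure properties of $\clh\XX$}

In this section $\XX$ is a non-empty subgroup closed class. By induction each $\clh_\alpha\XX$ is subgroup closed. The \emph{level} of an $\clh\XX$-group is the least $\alpha$ for which it lies in $\clh_\alpha\XX$; this is zero or a successor. Since every set of ordinals is bounded, a group which acts on a finite dimensional contractible complex with stabilizers in $\clh\XX$ is itself in $\clh\XX$.

\begin{lemma}\label{exact}
Every group in $\clh\XX\setminus\clh_\alpha\XX$ has a subgroup in $\clh_{\alpha+1}\XX\setminus\clh_\alpha\XX$.
\end{lemma}
\begin{proof}
Among the subgroups outside $\clh_\alpha\XX$ choose one, $K$, of least level. There is a finite dimensional contractible $K$-complex whose stabilizers have smaller level, and by minimality these lie in $\clh_\alpha\XX$.
\end{proof}

The next lemma is a variant of \cite[Theorems 2.4 and 2.8]{dklt}, which are topological forms of an argument of Auslander \cite{aus}. We include a proof because the subgroups $G_s$ will be of arbitrary cardinality.

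\begin{lemma}\label{union}
Let $n<\omega$ and let $G$ be generated by subgroups $G_s$, $s\in S$, where $|S|\le\aleph_n$. For finite $F\subseteq S$ put $G_F=\langle G_s:s\in F\rangle$. There is a contractible $G$-complex of dimension at most $n+1$ in which each stabilizer is conjugate to some $G_F$.
\end{lemma}
\begin{proof}
By an \emph{$S$-model} we mean a CW-complex $E$ in which each cell $\sigma$ is labelled by a finite set $\ell(\sigma)\subseteq S$, in such a way that for every finite $F\subseteq S$ the cells with $\ell(\sigma)\supseteq F$ form a contractible subcomplex $E_F$. If $S$ is finite then a point labelled $S$ is an $S$-model. We show by induction on $n$ that $\omega_n$ has a model of dimension at most $n+1$. We may suppose that each $\beta<\omega_n$, regarded as a set of ordinals, has a model $D^\beta$ of dimension at most $n$.

We build an increasing chain of $\beta$-models $E^\beta$, $\beta\le\omega_n$, of dimension at most $n+1$. Start with a point labelled $\emptyset$, and take unions at limit ordinals. Given $E^\beta$, construct a cellular map $f\colon D^\beta\to E^\beta$ cell by cell, sending each cell $\sigma$ into the contractible complex $E^\beta_{\ell(\sigma)}$. Let $E^{\beta+1}$ be the mapping cylinder of $f$, with free end $D^\beta\times\{0\}$. Label $\sigma\times(0,1)$ by $\ell(\sigma)$ and $\sigma\times\{0\}$ by $\ell(\sigma)\cup\{\beta\}$. If $\beta\notin F$ then $E^{\beta+1}_F$ is the mapping cylinder of $D^\beta_F\to E^\beta_F$, and if $\beta\in F$ it is a copy of $D^\beta_{F\setminus\{\beta\}}$. In both cases it is contractible. This completes the induction.

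Now take an $S$-model $E$ of dimension at most $n+1$. Form $X$ from $G\times E$ by identifying $(g,x)$ with $(g',x)$ whenever $x$ lies in the open cell $\sigma$ and $g^{-1}g'\in G_{\ell(\sigma)}$. This is a $G$-complex with the required dimension and stabilizers. Recall that a union of a non-empty family of subcomplexes is contractible if all their finite intersections are contractible. The translates $gE$ cover $X$, and $g_0E\cap\dots\cap g_kE$ is a copy of the union of those $E_F$ for which $G_F$ contains every $g_0^{-1}g_j$. Such sets $F$ exist, and $E_F\cap E_{F'}=E_{F\cup F'}$, so this union is contractible. Hence $X$ is contractible.
\end{proof}

\begin{corollary}\label{closure}
The following groups belong to $\clh\XX$, where $n<\omega$.
\begin{enumerate}
\item The fundamental group of a graph of groups whose vertex groups are in $\clh\XX$.
\item The union of a chain of at most $\aleph_n$ groups in $\clh\XX$.
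\item The product $A\times L$, where $L\in\clh\XX$ and $A$ is torsion-free abelian with $|A|\le\aleph_n$.
\end{enumerate}
\end{corollary}
\begin{proof}
For (i) use the Bass--Serre tree, and for (ii) use Lemma \ref{union}. For (iii), Lemma \ref{union} applied to the cyclic subgroups of $A$ gives an action of $A\times L$ with stabilizers of the form $\Z^k\times L$. Each of these acts on $\R^k$ with stabilizers $L$.
\end{proof}

The groups in (i) and (ii) are torsion-free if the groups from which they are built are torsion-free. Our last observation is that the classical construction of Higman, Neumann and Neumann \cite{hnn} does not raise the level.

\begin{lemma}\label{two}
Every non-trivial torsion-free group $K\in\clh_{\alpha+1}\XX$ embeds in a torsion-free group in $\clh_{\alpha+1}\XX$ with exactly two conjugacy classes.
\end{lemma}
\begin{proof}
Let $X$ be a contractible $K$-complex of dimension at most $m$, where $m\ge2$, with stabilizers in $\clh_\alpha\XX$. Let $K'$ be the multiple HNN extension of $K$ with a stable letter $t_{a,b}$ and a relation $t_{a,b}at_{a,b}^{-1}=b$ for each pair of non-trivial elements $a,b\in K$. It is torsion-free. For each $a\ne1$ choose a cellular map $f_a\colon\R\to X$ with $f_a(r+1)=af_a(r)$. For each pair $(a,b)$ attach $K'\times_{\langle a\rangle}(\R\times[0,1])$ equivariantly to $K'\times_KX$, using $f_a$ and $t_{a,b}^{-1}f_b$ on the two sides of the strip. The result $X'$ is a tree of contractible spaces over the Bass--Serre tree, so it is contractible. It contains $X$, it has dimension at most $m$, and its stabilizers are trivial or conjugate to those of $X$.

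Repeat this $\omega$ times. In the union of the groups all non-trivial elements are conjugate. Its action on the union of the complexes shows that it lies in $\clh_{\alpha+1}\XX$.
\end{proof}

\section{Commuting elements and the displacement of cells}

Write $P(G)$ for the standard free resolution of $\Z$ over $\Z G$. Thus $P_n(G)$ has $\Z$-basis $G^{n+1}$, and $P(K)\subseteq P(G)$ when $K\le G$. Write $C(X)$ for the cellular chain complex of a $G$-complex $X$. We call a $\Z G$-chain map $\varphi\colon P(G)\to C(X)$ \emph{$d$-admissible} if it preserves augmentations and vanishes in all degrees greater than $d$. Such a map exists whenever $X$ is acyclic of dimension at most $d$.

An element $g$ \emph{displaces} a set $\Sigma$ of cells if $g\Sigma\cap\Sigma=\emptyset$. We identify a subcomplex with its set of cells, also when speaking of its cardinality.

\begin{lemma}\label{drop}
Let $\varphi\colon P(G)\to C(X)$ be $d$-admissible, with $d\ge1$. Let $K\le G$ and let $Y$ be a $K$-invariant subcomplex such that $\varphi(P(K))\subseteq C(Y)$. If some $g\in G$ centralizes $K$ and displaces $Y$, then there is a $(d-1)$-admissible map $P(K)\to C(Y)$.
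\end{lemma}
\begin{proof}
Let $\iota\colon P(K)\to P(G)$ be the inclusion. As $g$ centralizes $K$, both $\iota$ and $g\iota$ are augmentation preserving $\Z K$-chain maps from a free resolution to an exact one. So there is a $\Z K$-linear map $s$ of degree $1$ with
\[\partial s+s\partial=\iota-g\iota.\]
Let $\pi\colon C(X)\to C(Y)$ be the projection which kills the cells outside $Y$. It is $\Z K$-linear, although it need not be a chain map. We have $\pi\varphi\iota=\varphi\iota$. Also $\pi\varphi g\iota=0$, because $\varphi g\iota=g\varphi\iota$ takes its values in $C(gY)$. Put $h=\pi\varphi s$ and
\[\psi=\varphi\iota-\partial h-h\partial\colon P(K)\longrightarrow C(Y).\]
This is a $\Z K$-chain map homotopic to $\varphi\iota$, so it preserves augmentations. Now
\[h\partial=\pi\varphi(\iota-g\iota-\partial s)=\varphi\iota-\pi\partial\varphi s,\]
and therefore $\psi=(\pi\partial-\partial\pi)\varphi s$. Since $s$ raises degrees by one, $\varphi s$ vanishes in all degrees greater than $d-1$. Hence so does $\psi$.
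\end{proof}

We now iterate the lemma, spending one aleph on each dimension. This pattern of induction is familiar from Kuratowski's free set theorem \cite{kur} and from Osofsky's lower bounds for projective dimension \cite{oso}.

\begin{proposition}\label{key}
Let $d\ge0$, and let $X$ be a $G$-complex for which there is a $d$-admissible map $\varphi$. Let $\cA$ be a set of abelian subgroups of $G$ which contains the trivial subgroup and is closed under unions of chains. Then there are a subgroup $A\in\cA$ and a set $\Sigma$ of cells of $X$, both of cardinality less than $\aleph_d$, such that no $g\in G$ with $\langle A,g\rangle\in\cA$ displaces $\Sigma$.
\end{proposition}
\begin{proof}
We use induction on $d$. If $d=0$ then $g\varphi(1)-\varphi(1)=\partial\varphi(1,g)=0$ for every $g\in G$. The $0$-chain $\varphi(1)$ has augmentation $1$, so its support $\Sigma$ is finite, non-empty and $G$-invariant. Take $A$ to be trivial.

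Let $d\ge1$, put $\kappa=\omega_{d-1}$, and suppose that the conclusion is false. We choose elements $g_\xi\in G$ for $\xi\le\kappa$ by recursion. At stage $\xi$ let
\[K_\xi=\langle g_\eta:\eta<\xi\rangle,\]
and let $Y_\xi$ be the smallest subcomplex of $X$ with $\varphi(P(K_\xi))\subseteq C(Y_\xi)$. Then $Y_\xi$ is $K_\xi$-invariant, and both $K_\xi$ and $Y_\xi$ have cardinality at most $\aleph_{d-1}$. The earlier choices and the hypotheses on $\cA$ ensure that $K_\xi\in\cA$. By our supposition we can choose $g_\xi$ so that $\langle K_\xi,g_\xi\rangle\in\cA$ and $g_\xi$ displaces $Y_\xi$.

Put $K=K_\kappa$ and $Y=Y_\kappa$. These are the increasing unions of the $K_\xi$ and of the $Y_\xi$ for $\xi<\kappa$. The last element $g_\kappa$ centralizes $K$ and displaces $Y$, so Lemma \ref{drop} gives a $(d-1)$-admissible map $P(K)\to C(Y)$. Apply the inductive hypothesis to the abelian group $K$, the complex $Y$ and the set of all subgroups of $K$. We obtain a set $\Sigma$ of fewer than $\aleph_{d-1}$ cells of $Y$ which no element of $K$ displaces. As $\kappa$ is regular, $\Sigma\subseteq Y_\xi$ for some $\xi<\kappa$. But then $g_\xi\in K$ displaces $\Sigma$, a contradiction.
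\end{proof}

For cells $\sigma$ and $\tau$, the set $\{g:g\sigma=\tau\}$ is either empty or a left coset of the stabilizer $G_\sigma$. Taking $\cA$ to consist of all subgroups, we deduce the following.

\begin{corollary}\label{abelian}
If an abelian group $G$ acts on an acyclic $G$-complex of dimension at most $d$, then $G$ is the union of fewer than $\aleph_d$ cosets of cell stabilizers.\qed
\end{corollary}

\section{Coverings by cosets and the embedding theorem}

To turn Proposition \ref{key} into a fixed point theorem we need a group in which every covering by few cosets involves a subgroup containing $H$.

Let $H$ be a group, let $\kappa$ be an infinite regular cardinal, and let $Z$ be a set of cardinality $\kappa$. Let $B$ be the free product of $H$ with the free group on $Z$. For each function $f\colon Z\to H$ let $\theta_f$ be the automorphism of $B$ which is the identity on $H$ and sends each $z\in Z$ to $zf(z)$. Define
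\[L(H,\kappa)=\langle B,\ t_f\ (f\in H^Z)\mid t_fbt_f^{-1}=\theta_f(b)\ \ (b\in B)\rangle.\]
This is the semidirect product of $B$ by the free group on the letters $t_f$. Put
\[T=\{t_fz:f\in H^Z,\ z\in Z\}.\]
Projecting to that free group shows that every element of $T$ has infinite order.

\begin{lemma}\label{cosets}
Suppose that $T$ is covered by left cosets $g_iS_i$, $i\in I$, of subgroups $S_i\le L(H,\kappa)$, and that $|I|<\kappa$. Then some $S_i$ contains $H$.
\end{lemma}
\begin{proof}
Let $J$ be the set of those $i\in I$ for which there is a subset $Z_i\subseteq Z$ of cardinality $\kappa$ with $z^{-1}z'\in S_i$ for all $z,z'\in Z_i$. Fix such a subset for each $i\in J$. Choose pairwise distinct elements
\[x_\beta\in Z,\qquad y_i\in Z_i,\qquad z_{i,\beta}\in Z_i\qquad(i\in J,\ \beta<\kappa).\]
This can be done by a recursion of length $\kappa$, since there are $\kappa$ choices to make, each from a set of cardinality $\kappa$. Let $\Phi$ be the set of functions $Z\to H$ which take the value $1$ except possibly at the elements $z_{i,\beta}$. For $i\in J$ and $\beta<\kappa$ put
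\[\Phi_{i,\beta}=\{f\in\Phi:t_fx_\beta\in g_iS_i\}.\]

These sets cover $\Phi$. Indeed, given $f\in\Phi$, regularity provides an $i\in I$ such that $t_fx_\beta\in g_iS_i$ for $\kappa$ values of $\beta$. For any two such values $\beta,\gamma$ we have $x_\beta^{-1}x_\gamma\in S_i$, and so $i\in J$.

It follows that for some pair $(i,\beta)$, evaluation at $z_{i,\beta}$ maps $\Phi_{i,\beta}$ onto $H$. Otherwise we could define $f\in\Phi$ by giving it an omitted value at each $z_{i,\beta}$, and $f$ would lie in no $\Phi_{i,\beta}$. Fix such a pair, and write $z=z_{i,\beta}$.

Given $h\in H$, choose $f,f'\in\Phi_{i,\beta}$ with $f(z)=1$ and $f'(z)=h$. Both $t_f$ and $t_{f'}$ commute with $x_\beta$, so
\[u:=t_f^{-1}t_{f'}=(t_fx_\beta)^{-1}(t_{f'}x_\beta)\in S_i.\]
Also $w:=y_i^{-1}z\in S_i$. Since $f(y_i)=f'(y_i)=1$, we have
\[uwu^{-1}=\theta_f^{-1}\theta_{f'}(y_i^{-1}z)=\theta_f^{-1}(y_i^{-1}zh)=wh.\]
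Hence $h\in S_i$.
\end{proof}

\begin{proposition}\label{build}
Let $H$ be a group and let $d\ge1$. There is a group $Q_d\ge H$ of cardinality at most $(|H|+2)^{\aleph_d}$ such that $H$ fixes a point in every acyclic $Q_d$-complex of dimension at most $d$. If $H$ is torsion-free, or belongs to $\clh\XX$ for a subgroup closed class $\XX$, then the same is true of $Q_d$.
\end{proposition}
\begin{proof}
Put $L=L(H,\aleph_d)$. We define a chain of groups $R_\xi$, $\xi\le\omega_d$, starting with $R_0=L$ and taking unions at limit ordinals. Given $R_\xi$, form a graph of groups as follows. There is a central vertex with group $R_\xi$. For each torsion-free abelian subgroup $A\le R_\xi$ with $|A|<\aleph_d$ there is a vertex with group $A\times L_A$, where $L_A$ is a new copy of $L$. This vertex is joined to the centre by two edges. The first belongs to the maximal tree and identifies the two copies of $A$. The second has a stable letter which conjugates $L\le R_\xi$ onto $L_A$. Let $R_{\xi+1}$ be the fundamental group of this graph of groups, and put $Q_d=R_{\omega_d}$.

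The group $L$ is obtained from $H$ by two multiple HNN extensions. So if $H\in\clh\XX$, then Corollary \ref{closure} shows in turn that $L$, the groups $A\times L_A$ and all the $R_\xi$ lie in $\clh\XX$. Torsion-freeness is inherited in the same way. The cardinal $\mu=(|H|+2)^{\aleph_d}$ satisfies $|L|\le\mu$ and $\mu^{\aleph_d}=\mu$, so $|R_\xi|\le\mu$ for all $\xi\le\omega_d$ by induction.

Let $X$ be an acyclic $Q_d$-complex of dimension at most $d$. Apply Proposition \ref{key}, with $\cA$ the set of torsion-free abelian subgroups of $Q_d$, to obtain $A$ and $\Sigma$. Since $|A|<\aleph_d$ and $\omega_d$ is regular, $A\le R_\xi$ for some $\xi<\omega_d$. Hence there is $t\in Q_d$ such that $A$ and $tLt^{-1}$ generate their direct product. For every $y\in T$ we then have
\[\langle A,tyt^{-1}\rangle\cong A\times\Z,\]
so this subgroup is in $\cA$ and $tyt^{-1}$ does not displace $\Sigma$. In other words, no element of $T$ displaces $t^{-1}\Sigma$. Thus $T$ is covered by the sets $\{y\in L:y\sigma=\tau\}$ with $\sigma,\tau\in t^{-1}\Sigma$. There are fewer than $\aleph_d$ of these, and each is empty or a left coset of the stabilizer $L_\sigma$. By Lemma \ref{cosets}, $H\le L_\sigma$ for some $\sigma$.
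\end{proof}

\begin{proof}[Proof of Theorem \ref{embed}]
Let $H^\sharp$ be the free product of the groups $Q_d$, $d\ge1$, amalgamated along $H$. For (i), restrict the action to a subgroup $Q_d$ with $d$ at least the dimension of the complex. The other assertions follow from Proposition \ref{build} and Corollary \ref{closure}(i).
\end{proof}

\section{Proof of Theorem \ref{main}}

\begin{theorem}\label{general}
Let $\XX$ be a subgroup closed class of groups such that $\clh_1\XX\ne\XX$. Then $\clh_\alpha\XX<\clh_{\alpha+1}\XX$ for every ordinal $\alpha$. If $\clh_1\XX\setminus\XX$ contains a torsion-free group, then every $\clh_{\alpha+1}\XX\setminus\clh_\alpha\XX$ contains a torsion-free group with exactly two conjugacy classes.
\end{theorem}
\begin{proof}
The hypothesis implies that $\XX$ is non-empty. Choose $G_0\in\clh_1\XX\setminus\XX$, torsion-free if possible. Put $G_{\alpha+1}=G_\alpha^\sharp$, and for a limit ordinal $\alpha$ let $G_\alpha$ be the free product of the $G_\beta$ with $\beta<\alpha$. By Theorem \ref{embed} and Corollary \ref{closure}(i), every $G_\alpha$ lies in $\clh\XX$, and is torsion-free if $G_0$ is.

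We check by induction that $G_\alpha\notin\clh_\alpha\XX$. This holds for $\alpha=0$. If $G_{\alpha+1}$ were in $\clh_{\alpha+1}\XX$, it would act on a finite dimensional contractible complex with stabilizers in $\clh_\alpha\XX$. By Theorem \ref{embed}(i) one of these would contain $G_\alpha$, contrary to the inductive hypothesis. If $\alpha$ is a limit, then for each $\beta<\alpha$ the group $G_\alpha$ has a subgroup outside $\clh_\beta\XX$, so it lies in none of these classes.

By Lemma \ref{exact}, $G_\alpha$ has a subgroup $K\in\clh_{\alpha+1}\XX\setminus\clh_\alpha\XX$, which is necessarily non-trivial. If $K$ is torsion-free, Lemma \ref{two} embeds it in a torsion-free $\clh_{\alpha+1}\XX$-group with two conjugacy classes. That group contains $K$ and so is not in $\clh_\alpha\XX$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (i) is Theorem \ref{general} with $\XX=\FF$ and $G_0=\Z$.

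Let $G$ be an $\lhf$-group. If $|G|<\aleph_\omega$ then Lemma \ref{union}, applied to the cyclic subgroups of $G$, shows that $G\in\hf$. If $|G|=\aleph_\omega$ then $G$ is the union of a countable chain of smaller subgroups, and again $G\in\hf$. A finitely generated abelian group acts on a Euclidean space with finite stabilizers, so all abelian groups lie in $\lhf$. This proves one direction of (ii).

For the other direction, suppose that $\hf$ contains an abelian group of cardinality greater than $\aleph_\omega$. Passing to a subgroup, it contains one of cardinality $\aleph_{\omega+1}$. Choose an abelian $\hf$-group $G$ of this cardinality whose level is least possible. As $G$ is infinite, it acts on a contractible complex of some finite dimension $d$ with stabilizers of smaller level. By minimality these have cardinality at most $\aleph_\omega$. Corollary \ref{abelian} now gives $|G|\le\aleph_d\cdot\aleph_\omega=\aleph_\omega$, a contradiction.

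In particular the free abelian group of rank $\aleph_{\omega+1}$ lies in $\lhf\setminus\hf$. We have seen that no group of smaller cardinality does so, and this proves (iii).
\end{proof}

\section{The cardinality of the examples}

Let $G_\alpha$ be the groups constructed in the proof of Theorem \ref{general}, with $\XX=\FF$ and $G_0=\Z$. Theorem \ref{embed}(iv) and induction give
\begin{equation}\label{size}
|G_\alpha|\le(|\alpha|+2)^{\aleph_\omega}.
\end{equation}
The next lemma gives bounds in the other direction. Its first part was noted in \cite[Section 4]{jkl}.

\begin{lemma}\label{lower}
Let $\lambda$ be an infinite cardinal and let $G\in\hf$ have cardinality at most $\lambda$.
\begin{enumerate}
\item $G\in\clh_\beta\FF$ for some $\beta<\lambda^+$.
\item If $\lambda<\aleph_\omega$ then $G\in\clh_{\omega_1+1}\FF$, and if $\lambda=\aleph_\omega$ then $G\in\clh_{\omega_1+2}\FF$.
\item If $\cf\lambda<\aleph_\omega<\lambda$ then $G\in\clh_{\lambda+1}\FF$.
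\end{enumerate}
\end{lemma}
\begin{proof}
(i) We use induction on the level of $G$, which we may assume is positive. Let $X$ be a finite dimensional contractible $G$-complex with stabilizers of smaller level. Any subcomplex with at most $\lambda$ cells is null-homotopic inside a $G$-invariant subcomplex with at most $\lambda$ cells. Iterating this $\omega$ times gives a contractible $G$-invariant subcomplex with at most $\lambda$ cells. Its stabilizers have levels less than $\lambda^+$ by induction, and these levels are bounded below $\lambda^+$ by regularity.

(ii) By (i), the finitely generated subgroups of $G$ lie in $\clh_{\omega_1}\FF$. Lemma \ref{union} gives the first assertion. The second follows by applying that lemma to a countable chain of smaller subgroups.

(iii) Write $G$ as the union of a chain of at most $\cf\lambda$ subgroups of cardinality less than $\lambda$. These lie in $\clh_\lambda\FF$ by (i), and Lemma \ref{union} applies.
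\end{proof}

\begin{theorem}\label{gch}
Assume the generalized continuum hypothesis, and let $\alpha>\omega_1$. The least cardinality of a group in $\clh_{\alpha+1}\FF\setminus\clh_\alpha\FF$ is
\[\begin{cases}
\aleph_\omega&\text{if }\alpha=\omega_1+1,\\
\alpha&\text{if $\alpha$ is a cardinal greater than }\aleph_\omega,\\
|\alpha|^{\aleph_\omega}&\text{otherwise.}
\end{cases}\]
In each case it is attained by a torsion-free group.
\end{theorem}
\begin{proof}
For the upper bounds it is enough, by Lemma \ref{exact}, to find a torsion-free group in $\hf\setminus\clh_\alpha\FF$ of at most the stated cardinality.

Suppose that $\alpha=\omega_1+1$. Let $H$ be the free product of one finitely generated torsion-free group from each $\clh_{\beta+1}\FF\setminus\clh_\beta\FF$ with $1\le\beta<\omega_1$; these exist by \cite[Section 5.5]{ffs}. Then $|H|=\aleph_1$ and $H\in\hf\setminus\clh_{\omega_1}\FF$. By Theorem \ref{embed}, the group $H^\sharp$ is torsion-free, lies in $\hf\setminus\clh_{\omega_1+1}\FF$, and has cardinality at most $\aleph_\omega$. The lower bound is Lemma \ref{lower}(ii).

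Suppose that $\alpha$ is a cardinal greater than $\aleph_\omega$. By \eqref{size}, each $G_\beta$ with $\beta<\alpha$ has cardinality at most $\max(|\beta|,\aleph_\omega)^+\le\alpha$. Hence their free product $G_\alpha$ has cardinality at most $\alpha$. The lower bound is Lemma \ref{lower}(i).

In the remaining case the upper bound is \eqref{size}. Put $\lambda=|\alpha|$. If $\lambda\le\aleph_\omega$ then $\lambda^{\aleph_\omega}=\aleph_{\omega+1}$ and $\alpha\ge\omega_1+2$, so the lower bound is Lemma \ref{lower}(ii). If $\cf\lambda>\aleph_\omega$ then $\lambda^{\aleph_\omega}=\lambda$, and we use Lemma \ref{lower}(i). Otherwise $\cf\lambda<\aleph_\omega<\lambda$, because $\aleph_\omega$ is singular. Then $\lambda^{\aleph_\omega}=\lambda^+$ and $\alpha\ge\lambda+1$, and we use Lemma \ref{lower}(iii).
\end{proof}

We do not know the least cardinalities without assumptions on cardinal arithmetic.

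\end{document}
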